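\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\PP}{{\bf P}}
\newcommand{\hh}{{\bf h}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cas}{\operatorname{Cas}}
\newcommand{\Real}{\operatorname{Re}}

\title{Approximation of Integral Manifolds by Algebraic Families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every germ of an integral manifold of the Griffiths
distribution, of any weight and dimension, can be approximated to any
finite order by part of the cohomology of an algebraic family of smooth
projective varieties. Thus a closed condition on jets of periods which
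holds for all algebraic families, whatever their rank and weight, already
follows from horizontality and the Hodge--Riemann relations.
\end{abstract}

\section{Introduction}

The Hodge filtration of a family of smooth projective varieties satisfies
the relation
\[
   dF^p \subset F^{p-1}
\]
found by Griffiths \cite{G}. Its period map is therefore an integral
manifold of a distribution on a period domain. Carlson and Toledo \cite{CT}
showed that already in weight two there are maximal integral manifolds which
depend on arbitrary functions. Algebraic varieties, on the other hand, come
in countably many families of finite dimension. One is led to ask whether
Griffiths' relation is the whole story. Do the periods of algebraic families
obey some further differential equation or inequality which an arbitrary
integral manifold violates?

When the rank is fixed, the known results point to further constraints. If
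the distribution is not the full tangent bundle, a very general Hodge
structure does not come from geometry; see \cite{Kr} for a discussion and
for conditional examples. The integral elements of many geometric families
are special \cite{AF}. Integral variations over an algebraic base satisfy
dimension bounds which fail for germs \cite{Kh}. Local systems of geometric
origin need not be Zariski dense in a character variety \cite{LL}.

We shall prove that no closed local constraint survives when the rank and
the weight are allowed to grow. Given any germ of a polarized variation of
Hodge structure, there is an algebraic family whose cohomology contains a
flat subspace on which the Hodge decomposition varies in the given way, to
any prescribed order and with arbitrarily small error
(Theorem~\ref{main}). This applies in particular to all the generic integral
manifolds of \cite{CT}.

The proof has three parts. An algebraic argument reduces the problem to
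germs generated by a single matrix function of one variable (section 3).
Variations in one variable are then approximated, in a weak sense, by
hypergeometric integrals in a very large number of variables (sections 4 and
5). Finally a Gaussian integral transform strengthens the approximation and
supplies the remaining parameters (section 6).

Several tools are borrowed. The forms in section 5 are of the kind
introduced by Schechtman and Varchenko \cite{SV}, and the cancellation in
Lemma~\ref{higgs} is the one behind the differential equations of
Dotsenko--Fateev integrals \cite{DF}. The scaling was suggested by the
classical limit of the Knizhnik--Zamolodchikov equations \cite{Re} and by
Berman's mean field limits \cite{Ber}. The normal form in section 3 is the
normalized potential of loop group theory \cite{DPW}, and the localization
in section 6 is Witten's \cite{W}.

\section{The local model}

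By a {\sl variation} we mean a polarized complex variation of Hodge
structure. This is a Hermitian bundle with an orthogonal grading
$W=\bigoplus W_k$ and a flat connection
\[
   D=\nabla+\theta+\theta^*,
\]
where $\nabla$ is unitary and preserves the grading, and the Higgs field
$\theta$ is a $(1,0)$-form which maps $W_k$ to $W_{k+1}$. For a real
variation of weight $n$ we put $W_k=H^{n-k,k}$. We shall shift gradings
freely. If the grading is omitted one has a {\sl harmonic bundle}
\cite{Si}. Write $\pi_k$ for the projection onto $W_k$ and
$F_k=\bigoplus_{j\le k}W_j$ for the Hodge filtration.

Consider a variation near $0\in\C^d$, and use $D$ to identify all fibers
with the fiber $H$ at the origin. There is a unique holomorphic function
$g(u)$ such that $g-1$ raises degrees and $F_k(u)=g(u)F_k(0)$. Horizontality
says that $g^{-1}dg$ has degree exactly one. By the Maurer--Cartan equation,
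\begin{equation}
   g^{-1}dg=dX, \qquad dX\wedge dX=0, \qquad X(0)=0,
   \label{potential}
\end{equation}
where $X=\sum X_\alpha u^\alpha$ takes values in the endomorphisms of degree
one. We call $X$ the {\sl potential}. Every such $X$ on a graded Hermitian
space comes from a variation. In weight two, (\ref{potential}) is the matrix
contact system of \cite{CT}.

The potential can also be computed from the Hodge metric. Write
$\langle v,v'\rangle_u=\langle \hh(u)v,v'\rangle_0$ for flat $v$ and $v'$.
Then
\begin{equation}
   \theta=-\tfrac12\,\hh^{-1}\partial\hh, \qquad
   dg=\theta|_{\bar u=0}\;g .
   \label{metric}
\end{equation}
For the second equation, set $\bar u=0$ in the Taylor expansion of
$\partial\pi_k=[\theta,\pi_k]$ and note that $\pi_k$ becomes
$g\pi_k(0)g^{-1}$. The equations (\ref{potential}) and (\ref{metric})
define a potential for any formal Hermitian matrix with $\hh(0)=1$ and
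$\theta\wedge\theta=0$, since then $\partial\theta=0$ as well. In all cases
$X_\alpha$ is a universal noncommutative polynomial in the Taylor
coefficients of $\hh$ of order at most $|\alpha|$.

Here is the main result. Cohomology groups carry the Hodge metric defined by
a relatively ample class, and the fibers need not be connected.

\begin{theorem}
Let $H$ be a polarized real variation of Hodge structure of weight $n$ near
$0\in\C^d$. Let $N$ be a positive integer and let $\epsilon>0$. Then there
are a Zariski open set $S\subset\C^d$ containing $0$, a smooth projective
morphism $f:{\cal Y}\to S$, an integer $r\ge0$, and a flat map
\[
   \iota:H_\R\longrightarrow R^{n+2r}f_*\R
\]
defined near $0$, with the following properties.
\begin{enumerate}
\item[(a)] At the origin $\iota$ is isometric and maps $H^{p,q}$ into
$H^{p+r,q+r}({\cal Y}_0)$.
\item[(b)] For all $p$ and $q$, every partial derivative of order at most
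$N$ of
\[
   \pi^{p+r,q+r}(u)\,\iota-\iota\,\pi^{p,q}(u)
\]
has norm less than $\epsilon$ at the origin. Here the $\pi$'s are the Hodge
projections.
\end{enumerate}
\label{main}
\end{theorem}

\noindent
If $H_\R$ has a rational structure, we can perturb $\iota$ so that it is
rational. Then (b) still holds, and (a) holds up to $\epsilon$.

Let us call a variation on a smooth algebraic variety {\sl geometric} if its
local system, restricted to some dense Zariski open set, is a direct summand
of $\bigoplus_i R^if_*\C$ for a smooth projective $f$. We use the standard
fact that such local systems are preserved by tensor products, by dominant
pullbacks, and by passage to semisimple subquotients of higher direct images
\cite{De2,Sa}.

Fix $N\ge2$. A {\sl jet} is a polynomial of degree at most $N$, without
constant term, with values in the endomorphisms of a Hermitian space. No
grading is assumed. The jet of a variation is the truncation of its
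potential.

\begin{definition}
A jet $X$ on $H$ is a {\sl limit} of jets $X^i$ on spaces $H^i$ if there are
isometric imbeddings $\iota_i:H\to H^i$ such that
\[
   \|\,{\bf m}(X^i)\,\iota_i-\iota_i\,{\bf m}(X)\,\|\longrightarrow 0
\]
for every monomial ${\bf m}$ in the coefficients and their adjoints. It is
{\sl attainable} if it is a limit of jets of geometric variations defined on
Zariski neighborhoods of $0\in\C^d$.
\end{definition}

\noindent
Limits and orthogonal summands of attainable jets are attainable. The jet of
a variation depends continuously on the base point, so after a small
translation we may suppose that the origin lies in the open set where the
family $f$ exists. Hence the restriction of an attainable jet to a
coordinate subspace is attainable. We shall prove that the jet of every
variation is attainable, and deduce Theorem~\ref{main} in section 7.

\section{Canonical jets}

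Call a jet $Y$ in variables $u_1,\dots,u_m$ {\sl canonical} if
\begin{equation}
   \frac{\partial Y}{\partial u_j}\equiv
   \Bigl(\frac{\partial Y}{\partial u_1}\Bigr)^j
   \qquad (j=1,\dots,m)
   \label{canonical}
\end{equation}
modulo terms of degree at least $N$. These equations eliminate, one at a
time, the derivatives with respect to $u_2,\dots,u_m$. So the coefficients
of $Y$ are universal noncommutative polynomials $P_\alpha$ in the
coefficients of $Y(u_1,0,\dots,0)$. Fix such polynomials, and for any jet
$Z$ in one variable put $\widehat Z=\sum P_\alpha(Z)u^\alpha$. Sections 4
to 6 are devoted to the proof of the following.

\begin{proposition}
If $Z$ is the jet of a variation in one variable, then $\widehat Z$ is
attainable for every $m$.
\label{key}
\end{proposition}

Granting this, we claim that {\sl every canonical jet is attainable}. Let
$Z$ be any jet in one variable, and let $\Lambda$ be the nilpotent shift on
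$\C^L$. Then $Z\otimes\Lambda$ has degree one for the grading by the basis
of $\C^L$, so it is the jet of a variation. The unit vector
$e=L^{-1/2}(1,\dots,1)$ is fixed up to $O(L^{-1/2})$ by any given monomial
in $\Lambda$ and $\Lambda^*$. The maps $v\mapsto v\otimes e$ therefore
exhibit $\widehat Z$ as a limit of the jets
$(Z\otimes\Lambda)^{\wedge}$. This proves the claim.

Canonical jets look very special, but they contain all the others as
subquotients.

\begin{lemma}
Let $X$ be the jet of a variation in $d$ variables. There is a canonical jet
whose restriction to a coordinate $d$-plane is block triangular, with $X$ as
one of its diagonal blocks.
\label{subquotient}
\end{lemma}

\noindent{\sl Proof.}
Let $H=H_0\oplus\cdots\oplus H_\ell$, and write $X$ also for the full
potential. Introduce a parameter $\zeta$. By (\ref{potential}) the operators
$p_i=\zeta\partial_i+\partial_iX$ on $H[[u,\zeta]]$ commute. Each term of
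$p_i$ either contains $\zeta$ or raises the degree, so $p^\alpha$ is
divisible by $\zeta^{|\alpha|-\ell}$. Put $k=N+\ell+1$ and
$B=\C[y_1,\dots,y_d]/(y)^k$. Consider the $\C[[u,\zeta]]$-linear surjection
\[
   \varpi:(B\otimes H)[[u,\zeta]]\to H[[u,\zeta]],\qquad
   y^\alpha\otimes v\mapsto p^\alpha v \quad (|\alpha|<k,\ v\in H).
\]
Modulo $\zeta^{N+1}$ it intertwines $\zeta\partial_i+y_i$ with $p_i$.

Next put $L=k^d$ and $m_i=L+k^{i-1}$. The substitution $y_i=a^{m_i}$ imbeds
$B$ in $B'=\C[a]/(a^{kL})$, because the monomials of degree less than $k$
go to distinct nonzero powers of $a$ and the others go to zero. Let $m=m_d$,
and consider on $B'\otimes H$ the operator
\[
   \zeta d+\omega,\qquad \omega=\sum_{j=1}^m a^j\,du_j .
\]
Identify the old variables with $u_{m_1},\dots,u_{m_d}$. On this plane take
a frame made of a basis of $\ker\varpi$, a basis of $1\otimes H$, and a
basis of a complement to $B\otimes H$. Extend it so that it is independent
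of the other variables. In the new frame $\omega$ has the following property
with $s=N+1$:
\begin{quote}
$(*)_s$\quad On the plane and modulo $\zeta^s$, the matrix $\omega$ is block
triangular with middle block $dX$.
\end{quote}

We now remove $\zeta$ from $\omega$, one degree at a time. Suppose that the
terms of degree less than $j-1$ in $u$ are independent of $\zeta$. The
integrability condition $\zeta\,d\omega+\omega\wedge\omega=0$ then shows
that the term $\omega_{j-1}$ of degree $j-1$ is closed. So there is a matrix
$\gamma$, homogeneous of degree $j$ in $u$, with
\[
   \zeta\,d\gamma=\omega_{j-1}|_{\zeta=0}-\omega_{j-1}.
\]
Changing the frame by $1+\gamma$ makes $\omega_{j-1}$ independent of
$\zeta$. If $(*)_s$ holds, then on the plane and modulo $\zeta^{s-1}$ the
matrix $\gamma$ is block triangular with middle block zero. Thus
$(*)_{s-1}$ holds after the change.

After $N$ steps, the terms of $\omega$ of degree less than $N$ form the
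differential of a jet $Y$, and $(*)_1$ holds. At $\zeta=0$ a change of frame
acts on $\omega$ by conjugation, so $Y$ satisfies (\ref{canonical}). This
proves the lemma.

\medskip
Make the three blocks orthogonal, and give the middle one the metric of $H$.
Conjugation by a constant matrix preserves (\ref{canonical}). By rescaling
the blocks we can make the off-diagonal ones tend to zero, and $X$ is an
orthogonal summand of the limit. To summarize:

\begin{lemma}
Proposition~\ref{key} implies that the jet of every variation is attainable.
\label{reduction}
\end{lemma}

\section{Variations on the line}

Let $Z$ be the jet of a variation in one variable on
$H=H_0\oplus\cdots\oplus H_\ell$. In proving Proposition~\ref{key} we may
add a summand on which $Z$ vanishes. So assume that $\ell\ge1$ and that all
the numbers $h_k=\dim H_k$ are positive. We first realize $Z$ by a variation
of a simple kind on a punctured sphere.

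Let $\Sigma=A\cup\{b,\infty\}$ be a finite subset of $\PP^1-\{0\}$, where
$A$ is nonempty and the union is disjoint. Let $\eta$ and $\beta$ be
positive rational numbers with
\begin{equation}
   \gamma:=(|A|+1)\eta+2\beta<\frac1{\ell+3}.
   \label{small}
\end{equation}
Put $d_0=\beta/h_0$, $d_\ell=-\beta/h_\ell$, and $d_k=0$ otherwise. Define
exponents
\[
   \alpha_{a,k}=k\eta\quad(a\in\Sigma,\ a\ne b),\qquad
   \alpha_{b,k}=d_k-k(|A|+1)\eta ,
\]
so that $\sum_{a\in\Sigma}\alpha_{a,k}=d_k$.

\begin{definition}
A variation $E$ on $\PP^1-\Sigma$ is {\sl elementary} if its Hodge bundles
are the trivial holomorphic bundles with fibers $H_k$, and if the following
hold.
\begin{enumerate}
\item[(a)] $\theta=\Theta(t)\,dt$ with $\Theta(t)=\sum_{a\in A}R_a/(t-a)$.
For each $k$ the restrictions of the $R_a$ span $\Hom(H_{k-1},H_k)$.
\item[(b)] If $x$ is a local coordinate at $a\in\Sigma$, the norm of a
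nonzero constant section of $H_k$ is comparable to $|x|^{\alpha_{a,k}}$.
\end{enumerate}
\end{definition}

\begin{lemma}
For some $\epsilon>0$, the jet $Z(\epsilon t)$ is the jet at $0$ of an
elementary variation.
\label{elementary}
\end{lemma}

\noindent{\sl Proof.}
Choose $\Sigma$ with $|A|\ge N+\max h_{k-1}h_k$, and choose $\eta$ so that
(\ref{small}) holds for small $\beta$. Put
\[
   \rho=|t-b|^{-2(|A|+1)\eta}\prod_{a\in A}|t-a|^{2\eta},
\]
and write $\rho=|\rho_0|^2$ near $0$ with $\rho_0$ holomorphic. Let
${\cal O}$ be the span of the forms $dt/(t-a)$, with squared norm
$\frac i{2\pi}\int\rho\,\omega\wedge\bar\omega$. Let ${\cal O}'$ be the
subspace of forms vanishing to order $N$ at $0$. It has codimension $N$.

Let $J$ be an $(N-1)$-jet of a one-form with values in the endomorphisms of
degree one. There is a unique matrix $\theta_J$ of forms in the orthogonal
complement of ${\cal O}'$ such that $\rho_0\theta_J$ has jet $J$. We look
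for a Higgs field $\epsilon\theta$ with $\theta=\theta_J+\theta'$, where
$\theta'$ has entries in ${\cal O}'$. If $\theta=\sum\omega_iR_i$ in an
orthonormal basis of ${\cal O}$, set
\[
   \mu(\theta)=\sum(R_i^*R_i-R_iR_i^*).
\]
Note that $\mu(\theta_J+\theta')=\mu(\theta_J)+\mu(\theta')$.

Let $J_0=Z'(0)\,dt$. We claim that for large $\tau$ one can choose $\theta'$
so that its coefficients span each $\Hom(H_{k-1},H_k)$ and
\[
   \mu(\theta_{J_0}+\theta')=\mu_0:=
   \tau\,(1/h_0,\,0,\dots,0,\,-1/h_\ell).
\]
For each $k$, subtract from $\tau/h_{k-1}$ and $\tau/h_k$ the sums
$\sum R_i^*R_i$ and $\sum R_iR_i^*$ formed from the
$\Hom(H_{k-1},H_k)$-component of $\theta_{J_0}$. This leaves positive
matrices $B$ and $B'$ with a common trace $c$. Take the matrices
$c^{-1/2}B'^{1/2}E_{ij}B^{1/2}$, with $E_{ij}$ the matrix units, as the
coefficients of that component of $\theta'$. This proves the claim.

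At this point the derivative of $\mu$ with respect to $\theta'$ maps onto
the traceless graded Hermitian matrices. Indeed, a matrix orthogonal to the
image commutes with the coefficients of $\theta'$, and so is scalar.

Now put $\beta=\tau\epsilon^2$ and consider the metric
\[
   \rho^k\Bigl(\frac{|t-b|^2}{1+|t|^2}\Bigr)^{d_k}\exp(\epsilon^2s)
   \quad\hbox{on } H_k .
\]
Here $s$ is graded, Hermitian, and of Sobolev class $W^{2,p}$ on $\PP^1$. We
take $p>1$ so close to $1$ that $\rho|\omega|^2$ lies in $L^{p'}$ for some
$p'>p$ and all $\omega\in{\cal O}$. Together with $\epsilon\theta$, this
metric defines a variation when its curvature satisfies
$\nabla^2+\epsilon^2[\theta,\theta^*]=0$.

Divide this equation by $\epsilon^2$ and conjugate it by
$\exp(\epsilon^2s/2)$. The left side becomes a $C^1$ function of
$(\epsilon,J,\theta',s)$ with values in the graded skew-Hermitian two-forms
of class $L^p$ whose trace has integral zero. At $\epsilon=0$ the equation
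is a Poisson equation for $s$, solvable exactly when $\mu(\theta)=\mu_0$. By
the preceding paragraph, its derivative with respect to $(\theta',s)$ is
onto, with finite-dimensional kernel. The implicit function theorem gives
solutions depending continuously on $(\epsilon,J)$ near $(0,J_0)$. Since $s$
is bounded, they are elementary variations when $\beta$ is positive and
rational.

Let $X$ be the potential of the solution. By elliptic regularity the
$(N-1)$-jet of $\epsilon^{-1}dX$ is continuous in $(\epsilon,J)$, and it
equals $J$ at $\epsilon=0$. By Brouwer's theorem, for all small $\epsilon$
it takes every value in a fixed neighborhood of $J_0$. In particular it
takes the value $Z'(\epsilon t)\,dt$. This proves the lemma.

\section{Hypergeometric integrals}

In this section we prove the following weak approximation theorem.

\begin{proposition}
Let $E$ be an elementary variation. There is a sequence of geometric
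variations $W$ on $\PP^1-\Sigma$ and of graded holomorphic maps
$\Phi:E\to W$ with $\theta\Phi=\Phi\theta$, such that
\[
   \nabla\Phi,\qquad \theta^*\Phi-\Phi\theta^*,\qquad \Phi^*\Phi-1
\]
tend to zero in $L^2$ on compact sets.
\label{weak}
\end{proposition}

\noindent
We shall construct $\Phi$ algebraically and show that it is almost bounded
at the punctures. A Bochner formula will then give the three estimates.

\subsection*{The local system}

Let $\kappa$ be a large integer such that $\nu=\beta\kappa$ is an integer
divisible by $h_0h_\ell$, and put $\delta=1/\kappa$. In this section $C$
denotes constants independent of $\kappa$.

Introduce a variable $t_0=z$, and for each $k=1,\dots,\ell$ introduce $\nu$
variables $t_j$, said to be of {\sl level} $k$. Attach the space $H_0$ to
$z$, and the space $H_k\otimes H_{k-1}^*$ to each variable of level $k$. Let
$T$ be the tensor product of all these spaces. Let $\Omega_{ij}$ be the
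action on the $i$-th and $j$-th factors of $\sum E_{pq}\otimes E_{qp}$,
summed over the matrix units of all the algebras $\End H_k$. Put
\[
   c_{a,0}=\alpha_{a,0},\qquad
   c_{a,j}=\alpha_{a,k}-\alpha_{a,k-1}\quad
   \hbox{for $t_j$ of level $k$}.
\]
Thus for $j\ne0$ we have $c_{a,j}=\eta$ if $a\ne b$, and
$-\gamma\le c_{b,j}\le0$. The Knizhnik--Zamolodchikov connection
\[
   D=d+\delta\sum_{i<j}\Omega_{ij}\,d\log(t_i-t_j)
      +\sum_{a\ne\infty}\sum_i c_{a,i}\,d\log(t_i-a)
\]
is flat and commutes with $\prod SL(H_k)$. Let $U\subset T$ be the isotypic
component of the representation $H_0$ of this group. It is nonzero by the
choice of $\nu$. We shall tacitly project elements of $T$ to $U$.

{\sl The local system $U$ is unitary and geometric.} To see this we use a
theorem of Belkale \cite{Be}, due for $sl_2$ to Ramadas \cite{Ra}. It says
that the genus zero conformal blocks of a simple Lie algebra, with the
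Knizhnik--Zamolodchikov connection, imbed flatly in the cohomology of a
family of smooth projective varieties as classes of holomorphic forms of top
degree. In particular they are unitary.

Up to multiplicity and a rank one factor with rational exponents, $U$ is the
tensor product over $k$ of the systems of coinvariants for $sl(H_k)$, where
for $k=0$ we place $H_0^*$ at infinity. The level is $\kappa-h_k$, and there
are at most $2\nu+2$ standard or dual standard factors. Since
$2\nu+2\le\kappa-h_k$, the conformal blocks are the full duals of these
coinvariants. The assertion follows.

Compactify the configuration space of the $t_i$ by stable rational curves.
That is, let ${\cal M}$ be the fiber, over the point given by $\Sigma$, of
the map between moduli spaces of stable pointed rational curves which
forgets the $t_i$. It is smooth and projective, with normal crossing
boundary. There is one boundary divisor $D_S$ for each set $S$ of at least
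two marked points of which at most one lies in $\Sigma$. Along $D_S$ the
points of $S$ collide. Two such divisors meet only if the sets are nested or
disjoint.

The map $z:{\cal M}\to\PP^1$ is semistable. The divisor $D_S$ lies over
$a\in\Sigma$ if $S$ contains both $z$ and $a$, and otherwise it is
horizontal. Over $\PP^1-\Sigma$ let ${\cal H}$ be the local system of
cohomology groups of degree $\ell\nu$ of the open fibers, with coefficients
in $U$. It is a summand of an admissible variation of mixed Hodge structure
\cite{SZ,Sa}. We write $F_k=F^{\ell\nu-k}{\cal H}$.

Say that a section of $U$ has {\sl order} at least $c$ along a divisor $x=0$
if its unitary norm is $O(|x|^c)$ at a general point. For a form of top
degree we use its coefficient with respect to a logarithmic volume form. We
claim that constant sections have order at least
\begin{equation}
   \sum_{t_i\in S}c_{a,i}-C\delta|S|
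   \label{order}
\end{equation}
along $D_S$. Here $a$ is the point of $\Sigma$ in $S$, and the sum is
omitted if there is none. Since $D$ has logarithmic poles, it suffices to
bound the eigenvalues of its residue from below.

If $\infty\notin S$, the residue is the sum in (\ref{order}) plus
\[
   \delta\sum_{i<j\ {\rm in}\ S}\Omega_{ij}
   =\frac\delta2\Bigl(\Cas(S)-\sum_{t_i\in S}\Cas(t_i)\Bigr),
\]
where $\Cas$ is the Casimir operator of the indicated factors. Casimir
operators are nonnegative, so the claim follows.

If $\infty\in S$, the residue is
$-\delta\sum'\Omega_{ij}-\sum_{a\ne\infty}\sum_{t_i\in S}c_{a,i}$, where
$\sum'$ runs over the pairs which meet $S$. Split $\Omega_{ij}$ into a
traceless part and the scalar $\sum_kq_{ik}q_{jk}/h_k$, where $q_{ik}$ is
the scalar by which the identity of $H_k$ acts on the $i$-th factor. For the
traceless part,
\[
   -\sum\nolimits'\Omega_{ij}
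   =\frac12\Bigl(\Cas(S^c)+\sum_{t_i\in S}\Cas(t_i)-\Cas(T)\Bigr)\ge-C
   \quad\hbox{on }U .
\]
The scalar part of $-\sum'\Omega_{ij}$ is at least $-\sum_kq_{Sk}q_k/h_k$,
where $q_{Sk}$ and $q_k$ are the sums of the $q_{ik}$ over $S$ and over all
variables. Now $\delta q_k/h_k=-d_k+O(\delta)$ by the choice of $\nu$, and
$c_{a,i}=\sum_kq_{ik}\alpha_{a,k}$. Since $\sum_a\alpha_{a,k}=d_k$, we
obtain (\ref{order}) again.

\subsection*{The forms}

Let $\Gamma$ be a forest whose vertices are the $t_i$ and the finite points
of $\Sigma$. Suppose that each $t_j$ is connected to $z$ or to a point of
$\Sigma$. Let $\omega_\Gamma$ be the form $dt=\bigwedge_{j\ne0}dt_j$ divided
by the product of the differences along the edges. Call an edge {\sl
special} unless it joins some $t_j$, $j\ne0$, to a point of $A$.

If $\infty\notin S$, the order of $dz\wedge\omega_\Gamma$ along $D_S$ is
$n_S-1$, where $n_S$ is the number of components of the restriction of
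$\Gamma$ to $S$. If $\infty\in S$, the order of
$z^{-1}dz\wedge\omega_\Gamma$ is the number of edges meeting $S$ minus the
number of $t_j\in S$ with $j\ne0$. This is nonnegative.

\begin{lemma}
If $\Gamma$ has at most $k\le\ell$ special edges and $v\in U$ is constant,
then the class of $v\,\omega_\Gamma$ lies in $F_k$.
\label{forest}
\end{lemma}

\noindent{\sl Proof.}
Let $D_S$ be horizontal. If $S$ contains $\infty$ or a point of $A$, the
order of $v\,\omega_\Gamma$ is at least $(|S|-1)\eta-C\delta|S|$, which is
positive. Otherwise all edges within $S$ are special, so $|S|\le n_S+\ell$,
and the order is at least
\[
   n_S-1-(\gamma+C\delta)|S| .
\]
By (\ref{small}) this is positive if $n_S\ge2$, and greater than $-1$ if
$n_S=1$.

In a family of connected sets which are pairwise nested or disjoint, each
member contains an edge lying in no smaller member. So the order is negative
along at most $k$ of the divisors through any point. The form therefore has
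a pole of total order at most $k$ beyond a logarithmic pole for the
canonical extension of $U$. The Hodge filtration for unitary coefficients is
given by the logarithmic complex of this extension \cite{Ti}, and it agrees
with the filtration by order of pole \cite[II.3.13]{De1}. This proves the
lemma.

\medskip
A {\sl chain} is a sequence of variables $x_0=z,x_1,\dots,x_k$ with $x_s$ of
level $s$. To a chain and a vector $v\in H_k$ associate the following
element of $T$. For each $s$, put the identity of $H_{s-1}$ in the
$H_{s-1}$ factor of $x_{s-1}$ and the $H_{s-1}^*$ factor of $x_s$. Put $v$
in the $H_k$ factor of $x_k$. For each variable $y$ off the chain, put the
appropriate component of $\Theta(y)$ in the two factors of $y$. Call the
result $[x_0,\dots,x_k;v]$, and define
\[
   \sigma_k(v)=(-\delta)^k\sum_{\rm chains}
   \frac{[x_0,\dots,x_k;v]\;dt}{(x_0-x_1)\cdots(x_{k-1}-x_k)} .
\]
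By Lemma~\ref{forest} its class lies in $F_k$. Put $\sigma_{\ell+1}=0$.

\begin{lemma}
The Gauss--Manin derivative of $\sigma_k(v)$ with respect to $z$ is
congruent to $\sigma_{k+1}(\Theta(z)v)$ modulo $F_k$.
\label{higgs}
\end{lemma}

\noindent{\sl Proof.}
Modulo exact forms we may differentiate each term along
$\partial/\partial x_0+\cdots+\partial/\partial x_k$. This vector field
annihilates the coefficient of the term, so only the connection matrix
contributes.

Consider first the scalars $c_{a,i}/(x_s-a)$. For $s=0$ they are functions
of $z$. For $s>0$ they add an edge to the forest, which is not special if
$a\in A$. If $a=b$, multiply by
\[
   1=\frac{(x_0-x_1)+\cdots+(x_{s-1}-x_s)+(x_s-b)}{z-b}
\]
to remove one special edge from each resulting term. In every case the
result lies in $F_k$.

There remain the terms $\delta\,\Omega/(x_i-y)$ with $y$ off the chain. Let
$y$ have level $s$. If $s>k+1$ they vanish. Suppose that $s\le k$. Then $y$
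interacts with the chain through $\End H_{s-1}$ and through $\End H_s$. We
compute both interactions from two facts. A matrix acts with opposite signs
on the two factors of an identity tensor. The operator
$\sum E_{pq}\otimes E_{qp}$ interchanges two copies of the same space.

The first interaction replaces
\[
   \frac1{x_{s-1}-x_s}\quad\hbox{by}\quad\frac1{(x_{s-1}-y)(x_s-y)} .
\]
It joins $x_{s-1}$ to $y$ by the identity, and it puts $\Theta(y)$ in the
$H_s$ factor of $y$ and the $H_{s-1}^*$ factor of $x_s$. The second replaces
\[
   \frac1{x_s-x_{s+1}}\quad\hbox{by}\quad\frac1{(x_s-y)(y-x_{s+1})},
\]
or multiplies by $1/(x_k-y)$ if $s=k$, and it interchanges the $H_s$ factors
of $x_s$ and $y$.

In both cases the chain is broken into a piece which ends at a variable $p$
of level $s$ and a piece which begins at another variable $q$ of level $s$.
The matrix $\Theta$ occupies the $H_s$ factor of $p$ and the $H_{s-1}^*$
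factor of $q$. In the first case $(p,q)=(y,x_s)$, and in the second
$(p,q)=(x_s,y)$. When we sum over all chains, each broken chain therefore
occurs twice, and the total coefficient is
\[
   \frac{\Theta(p)}{q-p}+\frac{\Theta(q)}{p-q}
   =\sum_{a\in A}\frac{R_a}{(p-a)(q-a)} .
\]
The pole along $p=q$ has cancelled. What is left is a sum over forests with
$k$ special edges, and so lies in $F_k$.

Finally suppose that $s=k+1$. The interaction lengthens the chain by $y$,
with coefficient $-\delta/(x_k-y)$ and terminal vector
\[
   \Theta(y)v=\Theta(z)v+\sum_{a\in A}\frac{(z-y)\,R_av}{(z-a)(y-a)} .
\]
The first term gives $\sigma_{k+1}(\Theta(z)v)$. In the others, write $z-y$
as the sum of the differences along the chain. This removes one of the $k+1$
special edges, so these terms lie in $F_k$. The lemma is proved.

\begin{lemma}
For $a\in\Sigma$, the class of $\sigma_k(v)$ modulo $F_{k-1}$ is represented
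by a section of $F_k$ which lies in the Deligne extension of ${\cal H}$ at
$a$ with exponents at least $\alpha_{a,k}-C\delta$.
\label{growth}
\end{lemma}

\noindent{\sl Proof.}
We first find a representative of order at least $\alpha_{a,k}-C\delta$
along each $D_S$ over $a$. The order is that of its product with
$dz/(z-a)$, or with $dz/z$ if $a=\infty$.

Let $a\in A$. Multiply each term of $\sigma_k(v)$ by
\[
   \frac{z-a}{x_k-a}=1+\frac{z-x_k}{x_k-a}.
\]
By Lemma~\ref{forest} this does not change the class modulo $F_{k-1}$. The
forest now has an edge from $x_k$ to $a$, and the scalar form has order
$n_S-1\ge0$. If $S$ contains the whole chain, the chain contributes $k\eta$
to (\ref{order}). If not, $z$ and $a$ lie in different components of $S$,
and $n_S-1\ge1\ge k\eta$. Each variable in $S$ off the chain contributes a
further $\eta-C\delta>0$. This gives the bound.

For $a=\infty$ the same argument applies to $\sigma_k(v)$ itself. The scalar
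form has nonnegative order, and it has positive order unless $S$ contains
the whole chain.

For $a=b$ we again use $\sigma_k(v)$ itself. The scalar form has order
$n_S-2$, which is at least the number of variables in $S$ off the chain.
Each of these contributes in all at least $1-\gamma-C\delta>0$. The
variables on the chain contribute at least $\alpha_{b,k}-C\delta$, because
$c_{b,j}\le0$ for $j\ne0$.

Now put $\alpha=\alpha_{a,k}-C\delta$. Extend $U$ so that the eigenvalues of
its residues lie in $[\alpha,\alpha+1)$ along the divisors over $a$, and in
$(-1,0]$ along the horizontal ones. Our representative is a section of the
top term of the relative logarithmic de Rham complex. The direct image of
this complex is coherent and has a logarithmic connection at $a$. Locally
$z-a=x_1\cdots x_s$ and $U$ is a sum of systems of rank one. As in
Steenbrink's computation \cite{St}, the residue acts on the cohomology
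sheaves of the special fiber through the residues of $U$ along the divisors
$x_i=0$. Its eigenvalues are therefore at least $\alpha$. This proves the
lemma.

\subsection*{The estimates}

By Lemma~\ref{higgs}, the $\sigma_k$ define a graded holomorphic map from
$E$ to ${\rm Gr}_F{\cal H}$ which commutes with the Higgs fields. It is not
zero. Indeed, the tensors $v\otimes\bigotimes_j\Theta(t_j)$ span $T$, so
some $\sigma_0(v)$ is a nonzero logarithmic form of top degree. Such a form
has a nonzero class, by the degeneration of the Hodge spectral sequence
\cite{Ti}.

Take the smallest step of the weight filtration which contains the image of
this map, and project to the corresponding graded quotient $W$. We obtain a
geometric variation and a nonzero map $\Phi:E\to W$ which commutes with the
Higgs fields. By admissibility, the Hodge and weight filtrations have
locally free bigraded quotients on the Deligne extensions. So
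Lemma~\ref{growth} and Schmid's norm estimates \cite{Sc} give
\[
   |\Phi|=O\bigl({\rm dist}(z,a)^{-C\delta}\bigr)
   \quad\hbox{near each } a\in\Sigma .
\]
Here we use the spherical chordal distance and the Hilbert--Schmidt norm.
The implied constant may depend on $\kappa$.

The Bochner formula for harmonic bundles \cite{Si} says that $\log|\Phi|$ is
subharmonic and that, up to a positive constant factor,
\begin{equation}
   \Delta|\Phi|^2=|\nabla\Phi|^2+|\theta^*\Phi-\Phi\theta^*|^2 .
   \label{bochner}
\end{equation}
The function $\log|\Phi|+C\delta\sum_a\log{\rm dist}(z,a)$ is bounded above,
so its Laplacian is at least $-C'\delta$ on the whole sphere. Rescale $\Phi$
so that this function has mean zero. By Green's formula it is then at most
$O(\delta)$, and its $L^1$ norm is $O(\delta)$, uniformly in $\kappa$.

Thus, as $\kappa\to\infty$, the function $|\Phi|^2$ stays bounded and tends
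to $1$ in $L^1$ on compact sets. Integrating (\ref{bochner}) against a
cutoff function shows that $\nabla\Phi$ and $\theta^*\Phi-\Phi\theta^*$ tend
to zero in $L^2$ on compact sets.

Consequently a subsequence of the $\Phi^*\Phi$ converges to a parallel
graded endomorphism of $E$ which has trace one and commutes with $\theta$.
Its matrix is holomorphic and bounded, hence constant. It commutes with the
$R_a$, hence is scalar. Multiplying $\Phi$ by $\sqrt{\dim H}$ completes the
proof of Proposition~\ref{weak}.

\section{The Gaussian transform}

We now prove Proposition~\ref{key}. By Lemma~\ref{elementary} we may rescale
the coordinate $z$ so that $Z$ is the jet of an elementary variation $E$.

Proposition~\ref{weak} gives no bound on the Higgs field of $W$, and so no
control of jets. To obtain such control we add $x\,dx$ to the Higgs field of
$E(\hbar x)$ and take cohomology along the $x$-line. For small $\hbar$ the
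cohomology is concentrated near $x=0$ and reproduces $E$. Deformations of
the function $x^2/2$ then produce the powers of the Higgs field which occur
in (\ref{canonical}). We carry this out first formally, then geometrically.

\subsection*{The formal construction}

The critical value of $-px-p^2/2+\sum_{j=1}^m w_jp^j$, as a function of $p$,
is a formal series in $w$ whose coefficients are polynomials in $x$. Let
$\varphi^0(x,w)$ be its part of degree at most $N$ in $w$. Fix $M>N$ with
$M\ge\deg_x\varphi^0+2$, and put
\[
   \varphi(x,w)=\varphi^0(x,w)+(\hbar x)^M,\qquad
   \varphi_j=\partial\varphi/\partial w_j .
\]
Then $\varphi_j\equiv\varphi_1^{\,j}$ modulo terms of degree $N$ in $w$, and
$\varphi^0=(x-w_1)^2/2$ on the $w_1$-axis.

Pull $E$ back by $z=\hbar x$ and add $d_x\varphi$ to its Higgs field. The
result is a harmonic bundle $E_w$ with flat connection
$D_w=D+d_x(\varphi+\bar\varphi)$. Multiplication by
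\[
   T_w=\exp\bigl(-2\Real(\varphi(x,w)-\varphi(x,0))\bigr)
\]
satisfies $D_wT_w=T_wD_0$. Using a unitary frame of $E$, expand everything
in powers of $\hbar$, $w$ and $\bar w$. Let the operators act on formal
series whose coefficients are $H$-valued Schwartz forms on the $x$-plane.

The leading term of $D_w$ is $d+d(\Real x^2)$. On functions and on two-forms
its Laplacian is the oscillator $-\Delta+4|x|^2$, which is invertible on
Schwartz space. On scalar one-forms its kernel is a line. So the formal
Laplacian has an inverse $G$ in degrees $0$ and $2$, and
\begin{equation}
   P_w=1-D_wGD_w^*-D_w^*GD_w
   \label{hodge}
\end{equation}
is the orthogonal projection onto the harmonic one-forms. These form a free
module of rank $\dim H$. Choose an isometry $e$ from $H[[\hbar]]$ onto the
harmonic forms at $w=0$ which, modulo $\hbar$, is multiplication by a scalar
form. The formal Hodge metric is
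\[
   \hh^{\rm form}(w)=e^*T_w^*P_wT_we .
\]

\begin{lemma}
The metric $\hh^{\rm form}$ has a potential. In the variables
$u_j=\hbar^jw_j$, its jet has coefficients in $\End H[[\hbar]]$ and reduces
to $\widehat Z$ modulo $\hbar$.
\label{formal}
\end{lemma}

\noindent{\sl Proof.}
Let $c=P_wT_wev$ and $c'=P_wT_wev'$. Each is $T_w$ applied to a fixed form
plus a $D_0$-exact one. Since exact forms are orthogonal to harmonic ones,
\[
   \frac\partial{\partial w_j}\langle c,c'\rangle
   =-2\langle\varphi_jc,c'\rangle .
\]
By (\ref{metric}), the component $\theta_j$ of the Higgs field is
$P_w\varphi_jP_w$ acting on harmonic forms.

By the K\"ahler identities \cite{Si}, the harmonic forms also represent the
cohomology of $\bar\partial+\theta+d_x\varphi$. Holomorphic functions act on
this cohomology by multiplication. So the $\theta_j$ commute, and
$\theta_j\equiv\theta_1^{\,j}$ modulo terms of degree $N$. The jet of the
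potential is therefore canonical, both in the $w_j$ and in the $u_j$.

It remains to compute it on the $u_1$-axis. There the substitution
$x=x'+w_1$ turns $E_w$ into the pullback of $E$ by $z=u_1+\hbar x'$, with
\[
   \varphi=x'^2/2+(u_1+\hbar x')^M .
\]
Parallel transport at fixed $x$ and at fixed $x'$ induce the same map on
cohomology. Hence $\hh^{\rm form}$ is, on this axis, a power series in
$\hbar$, $u_1$ and $\bar u_1$. At $\hbar=0$ the variables $x'$ and $u_1$
separate, and we obtain the metric of $E$ times $\exp(-4\Real u_1^M)$. Since
$M>N$, the jet of its potential is $Z$. This proves the lemma.

\subsection*{The geometric construction}

Now let $\hbar$ be a small positive number. Call a quantity {\sl moderate}
if it is $O(\hbar^{-C})$, where $C$ depends only on $N$ and $m$. Put
$R=\hbar^{-M-1}$, and let $B$ be the disk $|x|\le\hbar^{-1/2}$. For
$|w|\le1$ let ${\cal W}_w$ be the tensor product of the following three
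geometric variations on the punctured $x$-sphere.

\begin{enumerate}
\item The pullback $\lambda^*W$, where $W$ is given by
Proposition~\ref{weak} and $\lambda$ is a rational function. By Runge's
theorem we can take $\lambda$ as close as we please to $\hbar x$ on $2B$,
and to $0$ on $|x|\ge R/8$. We choose $\lambda$ after $W$, so that the Higgs
field of $\lambda^*W$ is regular and of norm at most $1$ on $|x|\ge R/4$.

\item The pullback of ${\rm Sym}^{2s}V$ by $\tau=\varphi(x,w)/s$, for a
large integer $s$. Here $V$ is the variation of a family of elliptic curves
over an open subset of the $\tau$-line, with
$|\theta(\partial/\partial\tau)|=1$ at $\tau=0$.

\item The unitary line bundle with monodromy $-1$ about $x=\pm R/2$.
\end{enumerate}

The second factor imitates the twist by $\varphi$. Take a graded unitary
frame of $V$ in which $\nabla=d+O(|\tau|)$ and $\theta$ has the entry
$(1+O(|\tau|))\,d\tau$. Let $e_0,\dots,e_{2s}$ be the induced unitary frame
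of ${\rm Sym}^{2s}V$. For fixed $\hbar$ and $|x|\le2R$, the connection form
of $\nabla$ is $O(1/s)$, and
\[
   \theta e_j=(1+O(1/s))\,\frac{\sqrt{(j+1)(2s-j)}}s\;d\varphi\;e_{j+1}.
\]
Let $\psi$ be the normalized sum of the $e_j$ with $|j-s|\le\sqrt s$. As
$s\to\infty$, the quantities $\nabla\psi$, $\theta\psi-\psi\,d\varphi$ and
$\theta^*\psi-\psi\,d\bar\varphi$ tend to zero uniformly, in both the $x$
and the $w$ directions.

Over $B$ define $\Psi_w=(\Phi\circ\lambda)\otimes\psi\otimes1$, a map from
$E_w$ to ${\cal W}_w$. For fixed $\hbar$, by our choice of $W$, $\lambda$
and $s$ we can make it isometric, and make it intertwine $\nabla$, $\theta$
and $\theta^*$, up to errors which are as small as we please in $L^2(B)$.
Given an integer $K$, we shall take all these errors so small that their
contribution to the formulas below is $O(\hbar^K)$.

For $|x|\ge R$ we have $\varphi_x\ne0$ and $|\varphi_j/\varphi_x|\le R/|x|$.
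For large $s$ the singular points of the second factor lie in $|x|>2R$, and
so they remain distinct as $w$ varies. The other singular points are fixed.
Hence the groups
\[
   {\cal V}_w=H^1(\PP^1,j_*{\cal W}_w),
\]
where $j$ is the inclusion of the punctured sphere, form a geometric
variation on a Zariski open set containing the ball $|w|\le1$.

By Zucker's theorem \cite{Z}, ${\cal V}_w$ is the space of harmonic $L^2$
one-forms, and its Hodge norm is the $L^2$ norm. We write $P_w$ also for the
projection onto this space. Thus the norm of a class is the least norm of a
closed form representing it. We need two estimates, in which the constants
do not depend on $W$, $\lambda$ or $s$.

\medskip\noindent{\sl The derivatives of the Hodge metric are moderate.}
Let $\chi(t)$ be a cutoff function equal to $0$ for $t\le1$ and to $1$ for
$t\ge2$. Lift $\partial/\partial w_j$ to
\[
   \frac\partial{\partial w_j}
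   -\chi(|x|/R)\,\frac{\varphi_j}{\varphi_x}\,\frac\partial{\partial x}.
\]
The flow of these fields preserves the singular points, and it distorts the
conformal structure at a bounded rate. The Higgs field of ${\cal W}$ is
moderate on these fields. For the first factor this holds by the choice of
$\lambda$. For the second it holds because $\varphi$ is constant along the
flow where $|x|\ge2R$.

Parallel transport along the flow therefore changes the $L^2$ norms of
one-forms at a moderate exponential rate. It induces the Gauss--Manin
connection, so the Higgs field of ${\cal V}$ is moderate.

Write $T_w$ also for this transport along the segment from $0$ to $w$. From
now on restrict $w$ to a ball of radius $\hbar^C\le\hbar$, so small that
$\|T_w^{\pm1}\|\le2$ and that $|\varphi(x,w)-\varphi(x,0)|\le1$ on $B$. The
Hodge metric of ${\cal V}$ is
\begin{equation}
   \hh(w)=P_0T_w^*P_wT_wP_0 .
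   \label{truemetric}
\end{equation}
We have $\frac14\le\hh\le4$, the first derivatives of $\hh$ are moderate,
and $\hh$ satisfies the harmonic map equation
\[
   2\,\partial_j\bar\partial_j\hh
   =\partial_j\hh\,\hh^{-1}\bar\partial_j\hh
   +\bar\partial_j\hh\,\hh^{-1}\partial_j\hh .
\]
The interior H\"older estimates for the Laplacian hold in the operator norm,
with constants independent of the rank. So all derivatives of $\hh$ of order
at most $N+1$ are moderate on the ball of half the radius.

\medskip\noindent{\sl Almost harmonic forms are close to harmonic ones.}
If the one-form $\xi$ is supported in $B$, then
\begin{equation}
   \|\xi-P_w\xi\|\le O(\hbar^{-C})\,\bigl(\|D\xi\|+\|D^*\xi\|\bigr).
   \label{gap}
\end{equation}
To see this, let $a$ be a compactly supported section of ${\cal W}_w$. Since
the metric is harmonic,
$\|Da\|^2=\|\nabla a\|^2+\|(\theta+\theta^*)a\|^2$.

Near $x=R/2$ the curvature of $\nabla$ is moderate. So on circles about this
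point with radii between $\hbar^C$ and $2\hbar^C$, its holonomy is within
$1/2$ of $-1$. This bounds the norm of $a$ on the annulus by a moderate
multiple of $\|\nabla a\|$. Now apply the Poincar\'e inequality on
$|x|\le R$ to the function $|a|$, which satisfies
$\bigl|d|a|\bigr|\le|\nabla a|$. We obtain
\[
   \|a\|_{L^2(B)}\le O(\hbar^{-C})\,\|Da\| .
\]
The same holds for two-forms and $D^*$. Finally $\xi-P_w\xi$ lies in the
closure of the orthogonal sum of the spaces of forms $Da$ and $D^*a'$.
Pairing $\xi$ with such forms gives (\ref{gap}).

\subsection*{Comparison}

For a formal series $\alpha$ of Schwartz forms, let $[\alpha]$ be its
truncation at total degree $K$, multiplied by a cutoff function supported in
$B$ and equal to $1$ on $\frac12B$. By Taylor's formula and the rapid decay
of the coefficients, the operation $\alpha\mapsto[\alpha]$ commutes with
$D_w$, $D_w^*$ and $T_w$ up to $O(\hbar^K)$. By the choice of $\Psi_w$ it
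follows that
\begin{align*}
   T_w\Psi_0[\alpha]&=\Psi_w[T_w\alpha]+O(\hbar^K),\\
   T_w^*\Psi_w[\alpha]&=\Psi_0[T_w^*\alpha]+O(\hbar^K),\\
   P_w\Psi_w[\alpha]&=\Psi_w[P_w\alpha]+O(\hbar^{K-C}).
\end{align*}
The implied constants depend on $\alpha$ and $K$, but $C$ does not. The
first two formulas hold because, over $B$, the transport acts only on the
second factor, where we know $\nabla\psi$, $\theta\psi$ and $\theta^*\psi$.
For the third, decompose $\alpha$ by (\ref{hodge}). The exact and coexact
parts go to forms which are exact and coexact up to $O(\hbar^K)$, and
(\ref{gap}) applies to the harmonic part.

Put $\iota=P_0\Psi_0[e]$, a map from $H$ to ${\cal V}_0$. Applying the three
formulas to (\ref{truemetric}), we find
\[
   \iota^*\iota=1+O(\hbar^{K-C}),\qquad
   \hh(w)\,\iota-\iota\,\hh^{\rm form}_K(w)=O(\hbar^{K-C}),
\]
where the subscript denotes truncation at degree $K$. The derivatives of
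order $N+1$ of the last difference are moderate. Use Taylor's formula on a
ball of radius $\hbar^{K/(N+1)}$. It shows that the Taylor coefficients of
this difference, up to order $N$, are $O(\hbar^{K/(N+1)-C})$.

Now let ${\bf m}$ be a monomial in the coefficients of the potential in the
variables $u_j=\hbar^jw_j$, and in their adjoints. It is a fixed power of
$\hbar^{-1}$ times a fixed polynomial in the Taylor coefficients of the
metric, and these are moderate. By Lemma~\ref{formal}, the jet $X$ of
${\cal V}$ therefore satisfies
\[
   {\bf m}(X)\,\iota-\iota\,{\bf m}(\widehat Z)
   =O(\hbar)+O(\hbar^{K/(N+1)-C_{\bf m}}),
\]
where $C_{\bf m}$ does not depend on $K$. The same holds after we replace
$\iota$ by the isometry $\iota(\iota^*\iota)^{-1/2}$. Given finitely many
monomials, choose $K$ large and then $\hbar$ small. This shows that
$\widehat Z$ is attainable, and proves Proposition~\ref{key}.

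\section{Existence results}

We can now prove Theorem~\ref{main}. By Proposition~\ref{key} and
Lemma~\ref{reduction}, the jet $X$ of $H$ is attainable. Let $W$ be a
geometric variation, with jet $X'$, and let $\iota$ be an isometry from the
fiber of $H$ at the origin to that of $W$. We may suppose that
${\bf m}(X')\iota-\iota\,{\bf m}(X)$ is as small as we please for any given
finite set of monomials.

First we make $\iota$ respect the gradings. Write $\iota=\sum\iota_j$ with
$\iota_j$ of degree $j$. Replace $W$ by a sum of shifted copies of itself,
one for each $j$, and replace $\iota$ by $(\iota_j)_j$. The new map has
degree zero. It is isometric, because $\sum\iota_j^*\iota_j$ is the part of
degree zero of $\iota^*\iota=1$. Each monomial is homogeneous, so the
Hilbert--Schmidt norms of the errors are unchanged.

Extend $\iota$ as a flat map. The projection onto $F_k(u)=g(u)F_k(0)$ is the
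orthogonal projection for the flat form which is $(-1)^j$ times the metric
in degree $j$. Its Taylor coefficients of order at most $N$ are therefore
universal polynomials in the $X_\alpha$, their adjoints, the operator
$(-1)^j$, and the projection onto $F_k(0)$. The last two commute exactly
with $\iota$. So (a) and (b) hold for the complex variation $W$.

Next we place $W$ in a single cohomology group. By Deligne's theorem
\cite[1.13]{De3}, a variation on an algebraic variety is an orthogonal sum
of irreducible ones. Moreover, an irreducible local system carries at most
one variation, up to a shift of the grading and a scaling of the metric.
Thus $W$ is a sum of shifted subvariations of local systems $R^if_*\C$.

Tensor each summand with a line of suitable Hodge type in the cohomology of
a power of a fixed elliptic curve, and take the disjoint union of the
resulting families. For large $r$ this imbeds $W$ isometrically in a local
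system $R^{n+2r}f_*\C$, with $W_k$ of type $(n-k+r,\,k+r)$. As noted in
section 2, we may suppose that the family is defined at the origin.

Finally, the complex conjugate of $\iota$ also satisfies (a) and (b). Hence
so does the real map $(\Real\iota,\,{\rm Im}\,\iota)$ into the cohomology of
two copies of the family. This completes the proof of Theorem~\ref{main}.

\medskip
Convexity turns the theorem into an exact statement. Fix $n$, $d$, $N$ and
$s$. Let ${\cal C}$ be the set of $N$-jets at $0\in\C^d$ of the matrices of
Hodge inner products $\langle v_i,v_j\rangle_u$, where $v_1,\dots,v_s$ are
flat real sections of a polarized real variation of weight $n$. Let
${\cal C}_{\rm geom}$ be the subset which comes from the Tate twists
$R^{n+2r}f_*\R(r)$ of the cohomology of algebraic families. Both sets are
convex cones, as one sees by taking direct sums. A dense convex subset of a
convex set in a finite-dimensional space contains its relative interior. We
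have therefore shown the following.

\begin{corollary}
The cone ${\cal C}_{\rm geom}$ is dense in ${\cal C}$, and every jet in the
relative interior of ${\cal C}$ comes from an algebraic family.
\end{corollary}

\subsection*{Remarks.}
Abelian varieties do not suffice for Theorem~\ref{main}. For a variation
obtained from weight one by tensor operations, the coefficients $X_\alpha$
commute with each other, and this property passes to limits. For a general
integral curve in weight two with $h^{2,0}>1$ and $h^{1,1}>0$ they do not
commute.

Our argument leaves two questions open. It gives no bound on $r$, so we do
not know whether families of surfaces suffice to approximate all integral
manifolds of weight two. It also approximates jets only, and we do not know
whether the approximation can be made uniform on a fixed neighborhood of the
origin.

\begin{thebibliography}{DPW}

\bibitem[AF]{AF} E. Allaud and J. Fernandez, Non-genericity of infinitesimal
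variations of Hodge structures arising in some geometric contexts,
arXiv:math/0605483.

\bibitem[Be]{Be} P. Belkale, Unitarity of the KZ/Hitchin connection on
conformal blocks in genus 0 for arbitrary Lie algebras, J. Math. Pures Appl.
98 (2012).

\bibitem[Ber]{Ber} R. Berman, Large deviations for Gibbs measures with
singular Hamiltonians and emergence of K\"ahler--Einstein metrics, Comm.
Math. Phys. 354 (2017).

\bibitem[CT]{CT} J. Carlson and D. Toledo, Generic integral manifolds for
weight two period domains, arXiv:math/0501078.

\bibitem[De1]{De1} P. Deligne, \'Equations diff\'erentielles \`a points
singuliers r\'eguliers, Lecture Notes in Math. 163, Springer, 1970.

\bibitem[De2]{De2} P. Deligne, Th\'eorie de Hodge II, Publ. Math. IH\'ES 40
(1971).

\bibitem[De3]{De3} P. Deligne, Un th\'eor\`eme de finitude pour la
monodromie, in Discrete groups in geometry and analysis, Birkh\"auser, 1987.

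\bibitem[DF]{DF} V. Dotsenko and V. Fateev, Conformal algebra and multipoint
correlation functions in 2D statistical models, Nuclear Phys. B 240 (1984).

\bibitem[DPW]{DPW} J. Dorfmeister, F. Pedit and H. Wu, Weierstrass type
representation of harmonic maps into symmetric spaces, Comm. Anal. Geom. 6
(1998).

\bibitem[G]{G} P. Griffiths, Periods of integrals on algebraic manifolds I,
II, Amer. J. Math. 90 (1968).

\bibitem[Kh]{Kh} N. Khelifa, Global variations of Hodge structures of
maximal dimension, arXiv:2412.07053.

\bibitem[Kr]{Kr} T. Kreutz, Hodge structures not coming from geometry,
arXiv:2308.16164.

\bibitem[LL]{LL} A. Landesman and D. Litt, Geometric local systems on very
general curves and isomonodromy, arXiv:2202.00039.

\bibitem[Ra]{Ra} T. R. Ramadas, The ``Harder--Narasimhan trace'' and
unitarity of the KZ/Hitchin connection: genus 0, Ann. of Math. 169 (2009).

\bibitem[Re]{Re} N. Reshetikhin, The Knizhnik--Zamolodchikov system as a
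deformation of the isomonodromy problem, Lett. Math. Phys. 26 (1992).

\bibitem[Sa]{Sa} M. Saito, Mixed Hodge modules, Publ. RIMS 26 (1990).

\bibitem[Sc]{Sc} W. Schmid, Variation of Hodge structure: the singularities
of the period mapping, Invent. Math. 22 (1973).

\bibitem[Si]{Si} C. Simpson, Harmonic bundles on noncompact curves, J. Amer.
Math. Soc. 3 (1990); Higgs bundles and local systems, Publ. Math. IH\'ES 75
(1992).

\bibitem[St]{St} J. Steenbrink, Limits of Hodge structures, Invent. Math. 31
(1976).

\bibitem[SV]{SV} V. Schechtman and A. Varchenko, Arrangements of hyperplanes
and Lie algebra homology, Invent. Math. 106 (1991).

\bibitem[SZ]{SZ} J. Steenbrink and S. Zucker, Variation of mixed Hodge
structure I, Invent. Math. 80 (1985).

\bibitem[Ti]{Ti} K. Timmerscheidt, Mixed Hodge theory for unitary local
systems, J. Reine Angew. Math. 379 (1987).

\bibitem[W]{W} E. Witten, Supersymmetry and Morse theory, J. Differential
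Geom. 17 (1982).

\bibitem[Z]{Z} S. Zucker, Hodge theory with degenerating coefficients: $L_2$
cohomology in the Poincar\'e metric, Ann. of Math. 109 (1979).

\end{thebibliography}

\end{document}
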